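# MINIMAX AND ADAPTIVE ESTIMATION OF LINEAR FUNCTIONALS OVER HEREDITARY PARAMETER SPACES

Claude

*Autonomous unpublished manuscript*

*A class of nonnegative signals is hereditary if it contains everything lying between zero and one of its members. The minimax risk for estimating a linear functional is determined, up to universal constants, over every such class. No convexity, symmetry or entropy condition is needed. The risk is given by a modulus of continuity which compares the origin with a mixture, so that estimation over the whole class is no harder than detection at the origin. The same modulus determines which risks can be attained simultaneously over an arbitrary collection of hereditary classes. For signals of both signs in $d$ dimensions it gives the minimax risk within a factor $\ln(ed)$.*

**1. Introduction.** Consider the white noise model on an interval,

$$dY(t)=f(t)\,dt+\sigma\,dW(t), \tag{1}$$

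and the sequence model on a finite or countable index set,

$$Y_i=f_i+\sigma Z_i. \tag{2}$$

Here $W$ is a Brownian motion, the $Z_i$ are independent $N(0,1)$ variables and $\sigma=n^{-1/2}$. The signal $f$ is square integrable, and $\langle f,g\rangle$ stands for $\int fg$ or $\sum f_ig_i$. We wish to estimate $Tf=\langle a,f\rangle$. The only assumption on the loading $a$ is that $af$ is integrable for each $f$ in the parameter space $\mathcal F$. Write

$$R^*(\sigma,\mathcal F)=\inf_{\hat T}\sup_{f\in\mathcal F}E_f(\hat T-Tf)^2 .$$

For convex $\mathcal F$ the problem was solved by Ibragimov and Has'minskii (1984), Donoho and Liu (1991) and Donoho (1994). Up to universal constants the minimax risk is $\omega^2(\sigma,\mathcal F)$, where

$$\omega(\varepsilon,\mathcal F)=\sup\{|Tg-Tf|: f,g\in\mathcal F,\ \|g-f\|_2\le\varepsilon\}.$$

Motivated by adaptive estimation, Cai and Low (2004) turned to nonconvex spaces. For a union of $N\ge2$ pairwise intersecting closed convex sets they proved

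$$\tfrac18\,\omega^2(\sigma,\mathcal F)\le R^*(\sigma,\mathcal F)\le C(\ln N)\,\omega^2(\sigma,\mathcal F). \tag{3}$$

Juditsky and Nemirovski (2020) give related results for other observation schemes. In sparse problems $N$ can be exponential in the dimension, and the two sides of (3) are then far apart. Cai and Low found the rate in two such problems by comparing the origin with a mixture prior.

Sharp results have since been obtained one class at a time. Collier, Comminges and Tsybakov (2017) treated the sum of the coordinates of a sparse vector, Collier, Comminges, Tsybakov and Verzelen (2018) treated adaptation to its sparsity, and Xie and Huang (2025) allowed arbitrary loadings. The estimators in these papers examine each coordinate separately, which is inadequate when the support has structure. Polyanskiy and Wu (2019) developed a general duality theory. Applied to a nonconvex $\mathcal F$, it leads to the chi-squared divergence between two arbitrary Gaussian mixtures, which has no closed form.

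This paper gives a counterpart of the convex theory for a large family of nonconvex spaces. Call a nonempty class $\mathcal F$ of nonnegative signals *hereditary* if

$$f\in\mathcal F\ \text{ and }\ 0\le g\le f\quad\text{imply}\quad g\in\mathcal F .$$

The nonnegative nearly black objects of Donoho, Johnstone, Hoch and Stern (1992) form such a class. So do the nonnegative signals supported in a member of any given family of sets, such as clusters, paths, trees or submatrices, and the nonnegative parts of weighted $\ell_p$ bodies for all $p\ge0$. Arbitrary unions and intersections of hereditary classes are hereditary.

For a prior $\mu$ define the energy

$$\mathcal E_\varepsilon(\mu)=\iint\exp\big(\langle f,g\rangle/\varepsilon^2\big)\,d\mu(f)\,d\mu(g),$$

and for $\kappa\ge e$ define the *mixture modulus*

$$\Omega(\varepsilon,\mathcal F,\kappa)=\sup\Big\{\Big|\int Tf\,d\mu(f)\Big|:\ \mathcal E_\varepsilon(\mu)\le\kappa\Big\}. \tag{4}$$

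The supremum is over finitely supported priors on $\mathcal F$. We omit $\kappa$ when it equals $e$. The main result is that for every hereditary class and every $T$,

$$\tfrac18\,\Omega^2(\sigma,\mathcal F)\le R^*(\sigma,\mathcal F)\le C\,\Omega^2(\sigma,\mathcal F). \tag{5}$$

Here and below $C$ denotes a universal constant whose value may change from line to line. Letting $\kappa$ vary gives a necessary and sufficient condition, again up to constants, for one estimator to attain prescribed risks over a collection of hereditary classes. The collection may be infinite and need not be nested. For adaptation over convex classes see Lepski (1990) and Cai and Low (2005).

The lower bound in (5) is standard. The energy is the second moment of a mixture likelihood ratio, the usual tool for lower bounds in detection [Ingster and Suslina (2003); Addario-Berry, Broutin, Devroye and Lugosi (2010)]. Abdalla, Paouris and Vershynin (2026) optimize a closely related quantity over priors and show that it is sharp for detection under regularity conditions. The content of (5) is the upper bound. A condition which refers only to the origin must produce an estimator that is accurate at every signal, however strong.

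The estimator selects a set of coordinates and is linear on that set. The data are revealed gradually. When a coordinate acquires too much influence on a certain mixture likelihood ratio, it is selected, and from then on it is replaced by pure noise. This keeps strong parts of the signal from causing false selections elsewhere, but it makes the revealed signal depend on the noise. The main technical step is an inequality for stopping times which shows that this dependence costs only a constant factor in signal strength.

The selection procedure is analyzed in Section 2, and the minimax and adaptation theorems are proved in Section 3. Section 4 treats signals of both signs in $\mathbb R^d$. There we obtain (5) only with an extra factor $\ln(ed)$, and we do not know whether it can be removed. Section 5 contains examples.

**2. Mixture modulus and a bias variance tradeoff.** We begin with elementary properties of the modulus. Part (ii) below is a form of the constrained risk inequality of Brown and Low (1996).

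LEMMA 1. *Suppose that $cf\in\mathcal F$ whenever $f\in\mathcal F$ and $0\le c\le1$.*

(i) *For $D\ge1$, both $\Omega(D\varepsilon,\mathcal F,\kappa)$ and $\Omega(\varepsilon,\mathcal F,\kappa^{D^2})$ are at most $D\,\Omega(\varepsilon,\mathcal F,\kappa)$.*

(ii) *If $E_0\hat T^2\le s^2$ and $E_f(\hat T-Tf)^2\le t^2$ for all $f\in\mathcal F$, then $\Omega(\sigma,\mathcal F,\kappa)\le t+\sqrt\kappa\,s$.*

PROOF. Let $\mu'$ be the image of $\mu$ under $f\mapsto f/D$. Then $\mathcal E_\varepsilon(\mu')=\mathcal E_{D\varepsilon}(\mu)\le\mathcal E_\varepsilon(\mu)^{1/D^2}$ by Jensen's inequality, which gives (i).

For (ii), put $P_\mu=\int P_f\,d\mu(f)$. Then $E_0(dP_\mu/dP_0)^2=\mathcal E_\sigma(\mu)$, so the Cauchy–Schwarz inequality gives

$$\Big|\int Tf\,d\mu\Big|\le t+\Big|\int\hat T\,dP_\mu\Big|\le t+\mathcal E_\sigma(\mu)^{1/2}s. \qquad\square$$

In the rest of this section we observe $Y=f+Z$ in $\mathbb R^d$ with $f\in\mathbb R^d_+$, and all $a_i$ are positive. For a nonnegative function $\varphi$ on $\mathbb R^d$ and $p\ne0$, write $\|\varphi\|_p=(E\varphi(Z)^p)^{1/p}$ and

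$$U_\rho\varphi(y)=E\varphi\big(\rho y+\sqrt{1-\rho^2}\,Z\big).$$

We use the hypercontractive inequality of Nelson (1973) and its reverse form, due to Borell (1982):

$$\|U_\rho\varphi\|_q\le\|\varphi\|_p\quad\text{if } 1<p<q,\ \ \rho^2\le\frac{p-1}{q-1}, \tag{6}$$

$$\|U_\rho\varphi\|_q\ge\|\varphi\|_p\quad\text{if } q<p<1,\ \ \rho^2\le\frac{1-p}{1-q}. \tag{7}$$

The next lemma says that weighting a Brownian path by a product of stopping times cannot greatly change the law of its endpoint. The bound holds however small the stopping times typically are.

LEMMA 2. *Let $B$ be a Brownian motion in $\mathbb R^d$ with respect to some filtration. Let $\tau_1,\dots,\tau_m$ be stopping times of that filtration with values in $[0,1]$, and put $V=\tau_1\cdots\tau_m$. Then for every positive measurable $G$,*

$$E\big[V\,G(B(1))\big]\ge9^{-m}\,\|G\|_{-2}\,EV. \tag{8}$$

PROOF. For $0<t\le1$ let $V_t=\prod_j(\tau_j\wedge t)$, and define $\varphi_t$ by

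$$\varphi_t\big(B(t)/\sqrt t\big)=E[V_t\mid B(t)].$$

We have $V_t\le3^mV_{t/3}$. The increment $B(t)-B(t/3)$ is independent of $(V_{t/3},B(t/3))$, so

$$E[V_{t/3}\mid B(t/3),B(t)]=E[V_{t/3}\mid B(t/3)].$$

After standardization, $B(t/3)$ and $B(t)$ have correlation $1/\sqrt3$. Hence $\varphi_t\le3^mU_{1/\sqrt3}\,\varphi_{t/3}$. By (6) and Hölder's inequality,

$$\|\varphi_t\|_2\le3^m\|\varphi_{t/3}\|_{4/3}\le3^m\|\varphi_{t/3}\|_1^{1/2}\|\varphi_{t/3}\|_2^{1/2}.$$

Now $\|\varphi_{t/3}\|_1=EV_{t/3}\le EV$. The number $s=\sup_t\|\varphi_t\|_2$ is at most one and satisfies $s\le3^m(sEV)^{1/2}$. Therefore

$$\|\varphi_1\|_2\le9^mEV. \tag{9}$$

We may assume that $EV$ and $\|G\|_{-2}$ are positive. By (9) and the Cauchy–Schwarz inequality,

$$E[V/G(B(1))]\le9^mEV/\|G\|_{-2}.$$

Since $(EV)^2\le E[VG(B(1))]\,E[V/G(B(1))]$, this proves (8). □

We now describe the selection procedure. Let $\pi$ be a finite positive measure with compact support in $\mathbb R^d_+$ and total mass $|\pi|$. For a word $\alpha=(\alpha_1,\dots,\alpha_m)$ in the letters $1,\dots,d$, write $|\alpha|=m$ and $x^\alpha=x_{\alpha_1}\cdots x_{\alpha_m}$. The empty word is allowed. Put

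$$L_\alpha(t,x)=\int g^\alpha\exp\big(\langle g,x\rangle-t\|g\|_2^2/2\big)\,d\pi(g).$$

These are the partial derivatives in $x$ of $L=L_\varnothing$. Each is either everywhere positive or identically zero, and each solves $\partial_tL_\alpha+\frac12\Delta L_\alpha=0$.

By adding an independent Brownian bridge to $tY$ we obtain a process $Y(t)=tf+W(t)$, $0\le t\le1$, where $W$ is a Brownian motion. Let $W'$ be a further independent Brownian motion. Define $X$ and $\tau_1,\dots,\tau_d$ by

$$\begin{aligned}X_i(t)&=Y_i(t\wedge\tau_i)+W_i'(t)-W_i'(t\wedge\tau_i),\\ \tau_i&=1\wedge\inf\{t:L_i(t,X(t))\ge a_i\}.\end{aligned} \tag{10}$$

Thus $X$ follows $Y$ until some coordinates reach their thresholds. These coordinates are switched to the increments of $W'$, and the process continues. The construction ends after at most $d$ switches. The selected set is

$$\hat S=\{i:\tau_i<1\}.$$

Let $Y'$ be an independent copy of $Y$. Given $\hat S$, the estimator $\sum_{i\in\hat S}a_iY_i'$ has bias $-\sum_{i\notin\hat S}a_if_i$ and variance $\sum_{i\in\hat S}a_i^2$. Both will be controlled through the power series

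$$H_\pi(x)=\sum_\alpha\frac{\|L_\alpha(1,\cdot)\|_{-2}}{9^{|\alpha|}\,|\alpha|!}\,x^\alpha,\qquad x\in\mathbb R_+^d, \tag{11}$$

where $\|0\|_{-2}=0$. Since $\|L_\alpha(1,\cdot)\|_{-2}\le\|L_\alpha(1,\cdot)\|_1=\int g^\alpha d\pi$, the series converges locally uniformly and $H_\pi(0)\le|\pi|$. The reverse Minkowski inequality gives

$$H_{c\pi}=cH_\pi\quad(c\ge0),\qquad H_{\pi+\pi'}\ge H_\pi+H_{\pi'}. \tag{12}$$

THEOREM 1. *Let $b,r\ge0$. Suppose that $Tg\le b$ on the support of $\pi$, and that $H_\pi(x)\ge2(Tx-r)$ whenever $0\le x\le f$. Then*

$$E_f\sum_{i\notin\hat S}a_if_i\le|\pi|+2r\qquad\text{and}\qquad E_f\sum_{i\in\hat S}a_i^2\le2b\,(|\pi|+r). \tag{13}$$

PROOF. Write $X_i(t)=f_i\,(t\wedge\tau_i)+B_i(t)$. By Lévy's characterization, $B$ is a Brownian motion for the filtration generated by $(W,W')$. The $\tau_i$ are stopping times of this filtration. Let $\theta_i=f_i\tau_i$, so that

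$$X(1)=\theta+B(1),\qquad0\le\theta\le f.$$

Put $M=E\,T\theta$. We bound $EL(1,X(1))$ from both sides in terms of $M$.

Each $L_\alpha$ grows at most exponentially, so the stochastic integrals in Itô's formula are martingales. Since $L_i(t,X(t))<a_i$ for $t<\tau_i$,

$$EL(1,X(1))=|\pi|+\sum_if_i\,E\int_0^{\tau_i}L_i(t,X(t))\,dt\le|\pi|+M. \tag{14}$$

On the other hand, expanding $e^{\langle g,\theta\rangle}$ gives

$$L(1,X(1))=\sum_\alpha\frac{f^\alpha\tau^\alpha}{|\alpha|!}\,L_\alpha(1,B(1)).$$

All terms are nonnegative. Applying Lemma 2 to each nonzero term, with $V=\tau^\alpha$, yields

$$EL(1,X(1))\ge EH_\pi(\theta)\ge2M-2r. \tag{15}$$

Together (14) and (15) give

$$M\le|\pi|+2r,\qquad EL(1,X(1))\le2(|\pi|+r).$$

The first bound in (13) follows because $\theta_i=f_i$ for $i\notin\hat S$.

For the second bound, note that $L_i(t,X(t))$ has drift $\sum_jf_j1\{t<\tau_j\}L_{ij}(t,X(t))\ge0$. It is therefore a nonnegative submartingale, and

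$$a_iP(i\in\hat S)\le EL_i(\tau_i,X(\tau_i))\le EL_i(1,X(1)).$$

Multiply by $a_i$ and sum over $i$. The condition on the support of $\pi$ gives $\sum_ia_iL_i\le bL$, which completes the proof. □

It remains to find a suitable $\pi$. This is where the modulus enters.

THEOREM 2. *Let $\mathcal F\subset\mathbb R^d_+$ be compact and hereditary, let $\kappa\ge e$ and let $r>\Omega(54,\mathcal F,\kappa)$. Then there is a measure $\pi$ with compact support in $\{g\in\mathbb R_+^d:Tg\le r\}$ such that*

$$|\pi|\le4r/\kappa\qquad\text{and}\qquad H_\pi(x)\ge2(Tx-r)\quad\text{for all }x\in\mathcal F. \tag{16}$$

PROOF. Let $\mathcal S=\{x\in\mathcal F:Tx=r\}$. If $\mathcal S$ is empty, then $T<r$ on $\mathcal F$ and we take $\pi=0$. Otherwise every finitely supported prior $\mu$ on $\mathcal S$ has $\mathcal E_{54}(\mu)>\kappa$. By weak approximation, every prior on the compact set $\mathcal S$ has $\mathcal E_{54}(\mu)\ge\kappa$.

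Fix such a prior $\mu$. Let $\eta=1/(54\sqrt2)$, and let $\pi_\mu$ be the image of $\mu$ under $x\mapsto\eta x/3$. Define

$$G_\alpha(y)=\int x^\alpha e^{\eta\langle x,y\rangle-\eta^2\|x\|_2^2/2}\,d\mu(x),\qquad A_\alpha=\|G_\alpha\|_1,\qquad Q_\alpha=\|G_\alpha\|_2 .$$

Then

$$A_\alpha=\int x^\alpha d\mu(x),\qquad Q_\alpha^2=\iint x^\alpha y^\alpha e^{\eta^2\langle x,y\rangle}d\mu(x)\,d\mu(y).$$

Words with $A_\alpha=0$ have $G_\alpha=0$ and are omitted below. Since $\sum_{|\alpha|=m}x^\alpha y^\alpha=\langle x,y\rangle^m$ and $2\eta^2=54^{-2}$,

$$\sum_\alpha\frac{(2\eta^2)^{|\alpha|}A_\alpha^2}{|\alpha|!}=\sum_\alpha\frac{\eta^{2|\alpha|}Q_\alpha^2}{|\alpha|!}=\mathcal E_{54}(\mu). \tag{17}$$

For the measure $\pi_\mu$ we have $L_\alpha(1,\cdot)=(\eta/3)^{|\alpha|}U_{1/3}G_\alpha$. By (7) and Hölder's inequality,

$$\|U_{1/3}G_\alpha\|_{-2}\ge\|G_\alpha\|_{2/3}\ge A_\alpha^2/Q_\alpha.$$

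Hence

$$\int H_{\pi_\mu}\,d\mu\ge\sum_\alpha\frac{(\eta/27)^{|\alpha|}A_\alpha^3}{Q_\alpha\,|\alpha|!}=:\Sigma .$$

The value of $\eta$ was chosen so that $(\eta/27)^{2/3}(\eta^2)^{1/3}=2\eta^2$. Thus

$$(2\eta^2)^{|\alpha|}A_\alpha^2=\Big(\frac{(\eta/27)^{|\alpha|}A_\alpha^3}{Q_\alpha}\Big)^{2/3}\big(\eta^{2|\alpha|}Q_\alpha^2\big)^{1/3}.$$

Hölder's inequality and (17) now give $\mathcal E_{54}(\mu)\le\Sigma^{2/3}\mathcal E_{54}(\mu)^{1/3}$. Consequently

$$\int H_{\pi_\mu}\,d\mu\ge\mathcal E_{54}(\mu)\ge\kappa. \tag{18}$$

Consider $\int H_\pi\,d\mu$ as a function of probability measures $\pi$ on $(\eta/3)\mathcal S$ and $\mu$ on $\mathcal S$. It is concave in $\pi$ by (12). It is affine and weakly continuous in $\mu$, which ranges over a compact convex set. Under these conditions the minimax theorem of Fan (1953) allows $\min_\mu$ and $\sup_\pi$ to be interchanged. By (18) there is then a probability measure $\pi_1$ with $H_{\pi_1}\ge\kappa-\frac14$ on $\mathcal S$. Since $H_{\pi_1}(0)\le1$ and $\kappa\ge e$,

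$$H_{\pi_1}(x)-H_{\pi_1}(0)\ge\kappa/2\qquad\text{for }x\in\mathcal S.$$

Put $\pi=(4r/\kappa)\pi_1$. If $x\in\mathcal F$ and $Tx\ge r$, then $x=sy$ with $y\in\mathcal S$ and $s=Tx/r\ge1$. The coefficients of $H_\pi$ are nonnegative, so

$$H_\pi(x)\ge s\,\big(H_\pi(y)-H_\pi(0)\big)\ge2Tx.$$

If $Tx<r$, the inequality in (16) is trivial. □

REMARK. Take $\kappa=e$. Theorems 1 and 2 then give a rule which, uniformly over $\mathcal F$, misses on average at most $4r$ of the functional and has $E\sum_{i\in\hat S}a_i^2\le5r^2$. The measure $\pi$ comes from a concave maximization problem, but no claim of computational efficiency is made.

**3. Minimax and adaptive estimators over hereditary spaces.** We return to the models (1) and (2), with a loading of arbitrary sign.

THEOREM 3. *There is a universal constant $C$ such that, for every hereditary class $\mathcal F$, every $T$ and every $\sigma>0$,*

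$$\tfrac18\,\Omega^2(\sigma,\mathcal F)\le R^*(\sigma,\mathcal F)\le C\,\Omega^2(\sigma,\mathcal F).$$

REMARK. If $\mathcal F$ is convex, replacing a prior by its mean does not increase the energy. Then $\Omega(\varepsilon,\mathcal F)=\sup\{|Tf|:f\in\mathcal F,\ \|f\|_2\le\varepsilon\}$, which is the two-point modulus at the origin.

Heredity cannot be dropped, even for convex cones of nonnegative signals. Let $\mathcal F=\{f\in\mathbb R^2:0\le f_2\le\delta f_1\}$ with $\delta>0$, and let $Tf=f_2$. Then $\Omega(\sigma,\mathcal F)\le\delta\sigma$. The minimax risk is nevertheless $\sigma^2$, since $\mathcal F$ contains arbitrarily long vertical segments.

Theorem 3 has a consequence which does not mention the modulus.

COROLLARY 1. *Let $\mathcal F$ be hereditary. Suppose that some test of $f=0$ against $\{f\in\mathcal F:|Tf|\ge r\}$ has both error probabilities at most $1/10$. Then $R^*(\sigma,\mathcal F)\le Cr^2$.*

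PROOF. No prior on the alternative has $\mathcal E_\sigma\le e$. Indeed, the average power against such a prior would be at most $\sqrt{e/10}<9/10$.

Now let $\mu$ be a prior on $\mathcal F$ with $\mathcal E_\sigma(\mu)\le e$, and suppose that $p=\mu(|Tf|\ge t)>0$. Conditioning on this event gives energy at most $e^{D^2}$, where $D^2=1+2\ln(1/p)$. Dividing the signals by $D$ brings the energy back to at most $e$. Hence $t/D<r$, which means that $p\le\exp\{(1-t^2/r^2)/2\}$. Integrating over $t$ gives $\Omega(\sigma,\mathcal F)\le3r$, and Theorem 3 applies. □

Conversely, Chebyshev's inequality turns an estimator into a test. So the minimax estimation error and the detection radius at the origin always have the same order.

We shall deduce Theorem 3 from a result on adaptation. Let $\{\mathcal F_\lambda\}$ be any collection of hereditary classes. Let $r_\lambda$ be target errors with $r_*=\inf_\lambda r_\lambda>0$. Define

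$$\mathcal F(t)=\{0\}\cup\bigcup_{\lambda:\,r_\lambda\le t}\mathcal F_\lambda,\qquad K=\sup_{t\ge r_*}\frac{\Omega\big(\sigma,\mathcal F(t),\,et/r_*\big)}{t}. \tag{19}$$

THEOREM 4. *There is a universal constant $C$ such that*

$$\frac18K^2\le\inf_{\hat T}\ \sup_\lambda\ \sup_{f\in\mathcal F_\lambda}\frac{E_f(\hat T-Tf)^2}{r_\lambda^2}\le CK^2. \tag{20}$$

REMARK. The targets $r_\lambda$ are thus simultaneously attainable, up to a constant, if and only if $K$ is bounded. In other words, the constrained risk inequality between the origin and a mixture is the only obstruction to adaptation. With $r_\lambda=\Omega(\sigma,\mathcal F_\lambda)$, the quantity $K^2$ is the order of the cost of adaptation.

The proof of Theorem 4 rests on the following finite-dimensional version. Its last step is a variant of the method of Lepski (1990).

LEMMA 3. *Consider model (2) in $\mathbb R^d$ with all $a_i>0$. Let $\mathcal G_0,\dots,\mathcal G_J$ be compact and hereditary, and suppose that*

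$$s_j:=2^js_0>\Omega(276\,\sigma,\mathcal G_j,e4^j),\qquad0\le j\le J.$$

*Then there is an estimator with $E_f(\hat T-Tf)^2\le Cs_j^2$ for all $j$ and all $f\in\mathcal G_j$.*

PROOF. Let $\xi_1,\dots,\xi_{26}$ be auxiliary independent standard normal vectors with average $\bar\xi$. The vectors $Y+\sqrt{26}\,\sigma(\xi_p-\bar\xi)$ are independent observations of $f$ with noise level $\sqrt{26}\,\sigma$. Note that $54\sqrt{26}<276$. After rescaling, we may therefore assume that there are 26 independent observations with unit noise and that $s_j>\Omega(54,\mathcal G_j,e4^j)$.

Theorem 2 gives measures $\pi_j$ with $|\pi_j|\le\frac32\,2^{-j}s_0$. The measure $\pi^{(l)}=\sum_{j\le l}\pi_j$ has mass at most $3s_0$, and $Tg\le s_l$ on its support. By (12),

$$H_{\pi^{(l)}}(x)\ge2(Tx-s_j)\qquad\text{for }x\in\mathcal G_j,\ j\le l.$$

Use one observation to select $\hat S$ with the measure $\pi^{(l)}$, and a second observation $Y'$ to form $\sum_{i\in\hat S}a_iY_i'$. For $f\in\mathcal G_j$ with $j\le l$, Theorem 1 bounds the mean absolute error of this estimator by

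$$5s_j+\sqrt{8s_ls_j}\le8\sqrt{s_ls_j}.$$

Let $\hat T_l$ be the median of the 13 independent estimators obtained from the 13 pairs of observations, and put $\Delta_l=|\hat T_l-Tf|$. Markov's inequality gives $P(\Delta_l>x)\le\binom{13}{7}(8\sqrt{s_ls_j}/x)^7$. Hence

$$E_f\Delta_l^6\le C(s_ls_j)^3\qquad\text{for }f\in\mathcal G_j,\ j\le l. \tag{21}$$

The same observations are used for every $l$.

Set $V_0=\hat T_0$. For $l\ge1$ let $V_l$ be the point of $[\hat T_l-s_l,\hat T_l+s_l]$ nearest to $V_{l-1}$. Our estimator is $\hat T=V_J$. Clearly $|V_j-Tf|\le s_j+\Delta_j$. The distance from $Tf$ to the $l$th interval is $(\Delta_l-s_l)_+$, and so

$$|V_l-Tf|\le\max\{|V_{l-1}-Tf|,\ (\Delta_l-s_l)_+\}.$$

It follows that

$$|\hat T-Tf|\le s_j+\Delta_j+\sum_{l>j}(\Delta_l-s_l)_+ .$$

For $f\in\mathcal G_j$, (21) gives $E\Delta_j^2\le Cs_j^2$ and

$$E(\Delta_l-s_l)_+^2\le E\Delta_l^6/s_l^4\le C2^{j-l}s_j^2.$$

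Minkowski's inequality completes the proof. □

PROOF OF THEOREM 4. Suppose first that $\hat T$ has risk at most $c^2r_\lambda^2$ on each $\mathcal F_\lambda$. The origin belongs to every class, so $E_0\hat T^2\le c^2r_*^2$. For $t\ge r_*$, Lemma 1(ii) gives

$$\Omega(\sigma,\mathcal F(t),et/r_*)\le ct+c\sqrt{e\,t\,r_*}\le(1+\sqrt e)\,ct.$$

Since $(1+\sqrt e)^2<8$, the lower bound follows.

For the upper bound, let $K$ now denote any finite positive number at least as large as the supremum in (19). Multiplying signals by $1\{a>0\}$ or by $1\{a<0\}$ preserves each class and does not increase energies. The moduli of $\langle a_+,\cdot\rangle$ and $\langle a_-,\cdot\rangle$ are therefore at most that of $T$. These two functionals can be estimated separately, so we may assume that $a\ge0$ and that $a$ is not almost everywhere zero.

We first treat finitely many signals $f_p\in\mathcal F_{\lambda_p}$. Let $j(p)$ be the least $j\ge0$ with $r_{\lambda_p}\le2^jr_*$. By monotone convergence there is a simple function $\tilde a=\sum_{i\le d}c_i1_{E_i}\le a$ such that

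$$\langle a-\tilde a,f_p\rangle\le Kr_*\qquad\text{for all }p. \tag{22}$$

Here $c_i>0$, and the $E_i$ are disjoint sets of finite positive measure with union $E$. Let $\Pi$ be the orthogonal projection onto the span of the $1_{E_i}$. After refining the partition we may also assume that

$$\|f_p1_E-\Pi f_p\|_2\le\sigma\qquad\text{for all }p. \tag{23}$$

Identify the range of $\Pi$ with $\mathbb R^d$ by means of the normalized indicators. The projected data follow model (2), and $\tilde Tx=\langle\tilde a,x\rangle$ has positive coefficients.

Let $\mathcal G_j$ consist of zero and all $x=b\,\Pi f_p$ with $j(p)\le j$, where $b=\sum b_i1_{E_i}$ and $0\le b_i\le1$. This class is compact and hereditary. Lift each such $x$ to $bf_p\in\mathcal F(2^jr_*)$, and lift zero to zero. Then $T(bf_p)\ge\tilde Tx$. The difference $bf_p-x$ is orthogonal to the range of $\Pi$, and by (23) its norm is at most $\sigma$. Lifting thus increases inner products by at most $\sigma^2$, and so multiplies $\mathcal E_{276\sigma}$ by at most $e$. Writing $\tilde\Omega$ for the modulus of $\tilde T$, we obtain from Lemma 1(i) that

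$$\tilde\Omega(276\sigma,\mathcal G_j,e4^j)\le\Omega\big(276\sigma,\mathcal F(2^jr_*),(e2^j)^2\big)\le276\sqrt2\,K2^jr_* .$$

Lemma 3 therefore applies with $s_j=400K2^jr_*$. Since $2^{j(p)}r_*\le2r_{\lambda_p}$, it yields together with (22) an estimator satisfying

$$E_0\hat T^2\le CK^2r_*^2\qquad\text{and}\qquad E_{f_p}(\hat T-Tf_p)^2\le CK^2r_{\lambda_p}^2\quad\text{for all }p. \tag{24}$$

Averaging over the auxiliary randomization preserves these bounds.

Finally, for each pair $(\lambda,f)$ with $f\in\mathcal F_\lambda$, consider the set of $\hat T\in L_2(P_0)$ which satisfy (24) for that pair. This set is convex and bounded. It is also closed, by Fatou's lemma along an almost surely convergent subsequence and the fact that $P_f\ll P_0$. Hence it is weakly compact. We have shown that any finitely many of these sets intersect. They therefore have a common element, which is the required estimator. □

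PROOF OF THEOREM 3. Apply Theorem 4 to the single class $\mathcal F$ with target error one. For $t\ge1$, Lemma 1(i) gives

$$\Omega(\sigma,\mathcal F,et)\le\sqrt{1+\ln t}\;\Omega(\sigma,\mathcal F)\le t\,\Omega(\sigma,\mathcal F).$$

Thus $K=\Omega(\sigma,\mathcal F)$. □

**4. Signals of both signs.** Call $\mathcal F\subset\mathbb R^d$ *solid* if $f\in\mathcal F$ and $|g_i|\le|f_i|$ for all $i$ imply $g\in\mathcal F$. Every union of coordinate subspaces is solid. The termwise bound (15) is not available for such classes. A different argument shows that the mixture modulus is still correct within a logarithm of the dimension, whereas the factor $\ln N$ in (3) can be of order $d$.

The argument also gives a geometric description of the risk. For a nonempty bounded set $\mathcal W\subset\mathbb R^d$ let $\gamma(\mathcal W)=E\sup_{w\in\mathcal W}|\langle w,Z\rangle|$, and put

$$\Gamma(\sigma,\mathcal F)=\inf_{\mathcal W}\Big\{\sigma\gamma(\mathcal W)+\sup_{f\in\mathcal F}\ \inf_{w\in\mathcal W}\sum_i|a_i-w_i|\,|f_i|\Big\}. \tag{25}$$

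THEOREM 5. *There are universal constants $C$ and $C'$ such that, for every nonempty solid $\mathcal F\subset\mathbb R^d$,*

$$\tfrac18\,\Omega^2(\sigma,\mathcal F)\le R^*(\sigma,\mathcal F)\le C\,\Gamma^2(\sigma,\mathcal F)\le C'\ln(ed)\,\Omega^2(\sigma,\mathcal F).$$

PROOF. The first inequality follows from Lemma 1(ii). For the others, reflect and rescale so that $a\ge0$ and $\sigma=1$. We use the following consequence of the Sudakov–Fernique inequality. If $0\in\mathcal A$ and $\phi$ is a 1-Lipschitz map between Euclidean spaces with $\phi(0)=0$, then

$$\gamma(\phi(\mathcal A))\le2\gamma(\mathcal A). \tag{26}$$

Fix $\mathcal W$, which we may assume contains zero. Let $\beta$ be the second term in (25), and assume that it is finite. For $w,w'\in\mathcal W$ define $u(w,w')$ by $u_i=a_i\wedge(w_i\vee w_i'\vee0)$, and let

$$\|y\|_*=\sup_{w,w'}|\langle u(w,w'),y\rangle|.$$

By (26), $E\|Z\|_*\le4\gamma(\mathcal W)$. Since $|a_i-u_i|\le|a_i-w_i|\wedge|a_i-w_i'|$,

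$$|Tf-Tg|\le\|f-g\|_*+2\beta\qquad\text{for all }f,g\in\mathcal F.$$

Choose $\hat f$ from a countable dense subset of $\mathcal F$ so as to minimize $\|Y-\hat f\|_*$ to within $\delta>0$. Then

$$|T\hat f-Tf|\le2\|Z\|_*+\delta+2\beta.$$

The $L_1$ and $L_2$ norms of a seminorm of a Gaussian vector are equivalent, so the second inequality follows.

For the third inequality take $r>\Omega(1,\mathcal F)$, and let $\mathcal S=\{x\in\mathcal F:x\ge0,\ Tx=r\}$. If $\mathcal S$ is empty, then $\mathcal W=\{0\}$ gives $\Gamma\le r$. Otherwise map $x$ to the square summable family $\Phi(x)=(x^\alpha/\sqrt{|\alpha|!})_\alpha$. For a finitely supported prior, $\|\int\Phi\,d\mu\|_2^2=\mathcal E_1(\mu)$.

Let $v$ be the element of least norm in the closed convex hull of $\Phi(\mathcal S)$. It has nonnegative entries, $v_\varnothing=1$, and $s^2:=\|v\|_2^2-1\ge e-1>1$. For $x\in\mathcal S$ we have $\langle v,\Phi(x)\rangle\ge\|v\|_2^2$, that is,

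$$\sum_{m\ge1}\frac1{\sqrt{m!}}\sum_{|\alpha|=m}v_\alpha x^\alpha\ge s^2. \tag{27}$$

Put $q_m^2=\sum_{|\alpha|=m}v_\alpha^2$. For each $x\in\mathcal S$ there is an $m\ge1$ with

$$\sum_{|\alpha|=m}v_\alpha x^\alpha>q_m(\sqrt m/3)^m. \tag{28}$$

Otherwise the Cauchy–Schwarz inequality and $m^m\le e^mm!$ would bound the left side of (27) by $s\{\sum_{m\ge1}(e/9)^m\}^{1/2}<s<s^2$.

Fix $m$. For a word $\zeta$ with $|\zeta|\le m$, let $b_\zeta^2$ be the sum of $v_\alpha^2$ over words $\alpha$ of length $m$ which begin with $\zeta$. Let $\mathcal U_m$ consist of zero and the unit vectors $(b_{\zeta i}/b_\zeta)_{i\le d}$ with $|\zeta|<m$ and $b_\zeta>0$. It has at most $(2d)^m$ elements. Summing over one letter at a time, starting with the last, gives

$$\sum_{|\alpha|=m}v_\alpha x^\alpha\le q_m\Big(\max_{u\in\mathcal U_m}\langle u,x\rangle\Big)^m\qquad\text{for }x\ge0. \tag{29}$$

Let $\mathcal A$ be the closed convex hull of $\bigcup_m(3r/\sqrt m)\,\mathcal U_m$. A union bound gives

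$$P\Big(\sup_{w\in\mathcal A}|\langle w,Z\rangle|>3rt\Big)\le2\sum_{m\ge1}(2d)^me^{-mt^2/2},$$

so $\gamma(\mathcal A)\le Cr\sqrt{\ln(ed)}$. By (28) and (29), $\max_{w\in\mathcal A}\langle w,x\rangle\ge Tx$ on $\mathcal S$. By scaling, the same holds for all nonnegative $x\in\mathcal F$ with $Tx\ge r$. Since $0\in\mathcal A$, every $f\in\mathcal F$ therefore satisfies

$$\max_{0\le x\le|f|}\ \min_{w\in\mathcal A}\ \langle a-w,x\rangle\le r.$$

The minimax theorem gives $w\in\mathcal A$ with $\sum_i(a_i-w_i)_+|f_i|\le r$. Take $\mathcal W=\{w\wedge a:w\in\mathcal A\}$ in (25) and apply (26). This yields $\Gamma(1,\mathcal F)\le Cr\sqrt{\ln(ed)}$. □

**5. Examples.** Theorem 3 reduces the minimax problem to an optimization over priors, in which neither an estimator nor the noise appears. We carry this out in three settings under model (2) in $\mathbb R^d$. The symbol $\asymp$ means equality up to universal constants.

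5.1. *Homogeneous families of supports.* Let $\mathcal I$ be a family of $k$-element subsets of $\{1,\dots,d\}$. Suppose that some group of permutations preserves $\mathcal I$ and acts transitively on the pairs $(I,i)$ with $i\in I\in\mathcal I$. Examples are all $k$-subsets, unions of a fixed number of equal blocks, cliques, perfect matchings, Hamilton cycles and subtensors of a given shape. For $0<h\le\infty$ let

$$\mathcal F=\{f:\ 0\le f_i\le h,\ \operatorname{supp}f\subset I\text{ for some }I\in\mathcal I\},\qquad Tf=\sum_if_i .$$

Let $I$ and $I'$ be independent and uniform on $\mathcal I$, and define $u(\kappa)>0$ by

$$E\exp\big(u(\kappa)^2\,|I\cap I'|\big)=\kappa.$$

Then

$$\Omega(\sigma,\mathcal F,\kappa)=k\min\{h,\sigma u(\kappa)\}. \tag{30}$$

To see this, draw $f$ from any prior and choose $I\in\mathcal I$ containing its support. Apply a uniformly random element of the group to the pair $(f,I)$. This does not increase the energy, which is invariant under permutations and convex in the prior. Next replace $f$ by $E(f\mid I)$. By Jensen's inequality this does not increase the energy either. Neither step changes the mean of $Tf$. By transitivity the resulting signal is $c1_I$, with $I$ uniform and $c\le h$ constant. Maximizing over $c$ gives (30).

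Theorem 3 now shows that for every such family

$$R^*(\sigma,\mathcal F)\asymp k^2\min\{h^2,\sigma^2u(e)^2\}. \tag{31}$$

The overlap of two random supports, which Cai and Low (2004) used for lower bounds in their examples, thus determines the minimax risk. For a finite nested sequence of such classes, ordered compatibly with the target errors, (19) and (30) also determine which adaptive risks are attainable.

5.2. *The total mass of a submatrix.* Let $\mathcal F$ consist of the nonnegative $d_1\times d_2$ matrices which vanish outside some $s_1\times s_2$ submatrix, and let $T$ be the sum of the entries. The nonzero entries may be unequal and arbitrarily large. For $\{i,j\}=\{1,2\}$ put

$$\psi_{ij}=\frac1{s_i}\ln\Big(1+\frac{d_j}{s_j^2}\ln\Big(e\binom{d_i}{s_i}\Big)\Big),\qquad\phi_{ij}=\frac{d_i}{s_i^2}\ln\Big(1+\frac{d_j}{s_j^2}\Big).$$

Consider testing $f=0$ against the members of $\mathcal F$ whose entries on some $s_1\times s_2$ submatrix are all at least $\sigma c$. Let $c^*$ be the infimum of those $c$ for which the sum of the error probabilities can be made less than $1/10$. Knight and Chhor [(2026), Theorem 1] prove that for all values of the dimensions

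$$(c^*)^2\asymp(\psi_{12}+\psi_{21})\wedge\phi_{12}\wedge\phi_{21}.$$

The first step in the proof of Corollary 1 gives $u(e)\le c^*$. In the other direction, Chebyshev's inequality gives $\sigma s_1s_2c^*\le C\sqrt{R^*(\sigma,\mathcal F)}$. Hence (31) yields

$$R^*(\sigma,\mathcal F)\asymp\sigma^2s_1^2s_2^2\,\big[(\psi_{12}+\psi_{21})\wedge\phi_{12}\wedge\phi_{21}\big]. \tag{32}$$

For $d_2=s_2=1$ this is the rate $\sigma^2s_1^2\ln(1+d_1/s_1^2)$ of Collier, Comminges and Tsybakov (2017).

5.3. *Separable constraints with arbitrary loadings.* Let $c_1,\dots,c_d$ be nondecreasing functions on $[0,\infty)$ with $c_i(0)=0$. Let $a\ge0$ be arbitrary, and take

$$\mathcal F=\Big\{f\ge0:\ \sum_ic_i(f_i)\le1\Big\}.$$

This includes weighted $\ell_p$ bodies for every $p\ge0$ and mixtures of such constraints. Let $\Lambda$ be the supremum of $\sum_ia_i\int x\,d\nu_i(x)$ over finitely supported probability measures $\nu_i$ on $\{x\ge0:c_i(x)\le1\}$ which satisfy

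$$\sum_i\int c_i\,d\nu_i\le1,\qquad\sum_i\iint\big(e^{xy/\sigma^2}-1\big)\,d\nu_i(x)\,d\nu_i(y)\le2. \tag{33}$$

This convex program involves only one-dimensional distributions. We show that $\Lambda/8\le\Omega(\sigma,\mathcal F)\le\Lambda$.

For nonnegative $z_i$ we have $\sum_i(e^{z_i}-1)\le e^{\sum z_i}-1$. So the marginals of any prior on $\mathcal F$ with energy at most $e$ satisfy (33), and $\Omega(\sigma,\mathcal F)\le\Lambda$.

Conversely, given (33), draw independent variables $\xi_i$ with laws $\frac14\nu_i+\frac34\delta_0$. Keep coordinate $i$ if $\sum_{j\ne i}c_j(\xi_j)\le\frac12$, and otherwise set it to zero. If some kept coordinate has $c_i(\xi_i)\le\frac12$, then $\sum_jc_j(\xi_j)\le1$. If none does, then at most one coordinate is kept. In both cases the resulting signal lies in $\mathcal F$.

By Markov's inequality, coordinate $i$ is kept with probability at least $\frac12$, and this event is independent of $\xi_i$. The mean of $T$ is therefore at least $\frac18\sum_ia_i\int x\,d\nu_i$. The energy is at most that of the product law of $\xi$, which by (33) is at most $e^{1/8}$. Hence $\Omega(\sigma,\mathcal F)\ge\Lambda/8$, and Theorem 3 gives

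$$R^*(\sigma,\mathcal F)\asymp\Lambda^2 .$$
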